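\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathcal C}}
\def\diam{{\rm diam\,}}
\def\conv{{\rm conv\,}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newenvironment{Proof}[0]
{\medskip \noindent {\it Proof.} \ }{\ \hfill $\Box$\medskip}

\begin{document}
\title{Quasisymmetric rigidity of self-affine Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All self-similar sets with disjoint pieces are quasisymmetrically equivalent. We show that self-affine Cantor sets can be rigid. We consider plane self-affine sets with disjoint pieces which satisfy a projection condition, so that line fibres appear under magnification. Let $E$ and $F$ be two such sets, where the matrices of $E$ are strongly irreducible and non-conformal. Then $E$ and $F$ are locally quasisymmetrically equivalent if and only if $E$ is an affine image of an open subset of $F$. For almost every system of at least four maps with positive matrices and overlapping projections, we determine all quasisymmetric maps: they are piecewise affine, and the self-maps of $E$ form a Higman--Thompson group.
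\end{abstract}
\maketitle

\section{Introduction}
Cantor sets are usually easy to deform. A compact metric space which is doubling, uniformly perfect and uniformly disconnected is quasisymmetrically equivalent to the middle-third set \cite[Proposition 15.11]{DS}. This applies to every self-similar set with disjoint pieces, and each of these sets has uncountably many quasisymmetric self-maps. Even its bi-Lipschitz class depends only on the contraction ratios, not on the position of the pieces \cite{CP,FM}. The well-known rigidity theorems for quasisymmetric maps concern connected spaces, such as boundaries of certain symmetric spaces \cite{Pa} and square Sierpi\'nski carpets \cite{BM}.

Bandt and K\"aenm\"aki \cite{BK} found that a self-affine Cantor set can look connected under magnification: its typical tangent sets are unions of parallel segments. This was extended to general linear parts, under a projection condition, in \cite{KKR,BKR}. It is natural to ask how much of the geometry of the set these fibres record. For diagonal carpets they give lower bounds on conformal dimension \cite{Ma,BHL}. The result closest to ours is due to K\"aenm\"aki, Ojala and Rossi \cite{KOR}. They proved that a quasisymmetric map between two horizontal carpets is quasi-Lipschitz, so that the carpets have the same dimension. Bi-Lipschitz equivalence of Bedford--McMullen carpets is studied in \cite{LLM,BKo}. We know of no classification of irreducible self-affine sets with fibres, for either kind of map.

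We show that for irreducible matrices the fibres record everything. By Theorem 1, the quasisymmetric type of the set determines its local affine type. By Theorem 2, for typical systems in an open class the quasisymmetric maps themselves are piecewise affine. Thus a totally disconnected set, which is covered by small affine copies of itself, can have a finitely presented group of quasisymmetries.
\smallskip

\emph{Basic definitions.} Let $f_j(x)=A_jx+a_j$, $j\in J=\{1,\dots,m\}$, $m\ge2$, be invertible affine contractions of $\R^2$, with attractor $E=\bigcup f_j(E)$. For a word $u=j_1\dots j_n$ put $f_u=f_{j_1}\circ\dots\circ f_{j_n}$ and $A_u=A_{j_1}\cdots A_{j_n}$. We call $E_u=f_u(E)$ a \emph{piece} of level $|u|=n$. The singular values $\ell_u\ge t_u$ of $A_u$ are its \emph{length} and \emph{thickness}. The address map is $\pi:J^\infty\to E$. The words ``open subset of $E$'' always refer to the relative topology.

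We say that $E$ is \emph{fibred} if the pieces $E_j$ are disjoint, $E$ is not contained in a line, and the following \emph{projection condition} holds. There is a constant $C$ such that, for each $u$, the orthogonal projection of $E_u$ onto the major axis of $A_u$ has no gap longer than $Ct_u$. This is true in particular if these projections are intervals for all long words, which is the kind of hypothesis used in \cite{BK,KKR,BKR}. Criteria are given in \cite[Section 5]{KS} and at the end of Section 3.
\smallskip

\emph{Quasisymmetric maps.} An embedding $\phi$ of one metric space into another is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[ \frac{|\phi x-\phi y|}{|\phi x-\phi z|}\le\eta\left(\frac{|x-y|}{|x-z|}\right)\qquad\mbox{for all } x,y,z \mbox{ with } x\ne z. \]
Bi-Lipschitz maps are examples. Our maps are defined on the Cantor set only. No extension to the plane is required.

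\begin{Thm}
Let $E$ and $F$ be fibred self-affine sets. Assume that the matrices of $E$ preserve no finite union of lines, and that $\sup_u\ell_u/t_u=\infty$. Then the following are equivalent.
\begin{enumerate}
\item[(i)] Some nonempty open subset of $E$ is quasisymmetrically equivalent to an open subset of $F$.
\item[(ii)] Some invertible affine map sends $E$ onto an open subset of $F$.
\end{enumerate}
For given $E$, only countably many systems, up to affine conjugacy, have a fibred attractor $F$ with these properties.
\end{Thm}

The matrices may involve arbitrary rotations, and those of $F$ may be reducible. A system has $6m$ parameters and the affine group has six, so moving a single piece will in general change the quasisymmetric type.

The assumptions on $E$ cannot simply be omitted. If $\ell_u/t_u$ is bounded, then $E$ is uniformly disconnected and \cite{DS} applies. The same can happen for irreducible matrices when the projection condition fails. For the diagonal sets of \cite{BK}, two points whose addresses have longest common prefix $u$ are at a distance comparable to $|x_1-y_1|+t_u$. Hence their rectangles can be moved vertically without changing the bi-Lipschitz class.
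\smallskip

\emph{Prefix exchanges.} Every self-affine set with disjoint pieces has some obvious quasisymmetries. Divide $E$ in two ways into the same finite number of pieces $E_{u_i}$ and $E_{w_i}$, and apply $f_{w_i}\circ f_{u_i}^{-1}$ on $E_{u_i}$. These maps are bi-Lipschitz. They form the Higman--Thompson group $V_m$, which is finitely presented \cite{Hi}. We show that typically there are no others.

Row vectors $\xi$ will be regarded as linear functionals. Let $\C$ be the cone of nonzero row vectors with nonnegative entries. The following overlap condition plays the role of the condition on vertical segments in \cite{BK}.
\begin{enumerate}
\item[(T)] For each $\xi\in\C$ the set $\xi(E)$ is an interval, and each of its interior points is interior to $\xi(E_v)$ for two disjoint pieces $E_v$.
\end{enumerate}

\begin{Thm}
Let $m\ge4$. The following holds for all systems outside a Lebesgue null subset of $\R^{6m}$. Suppose that the $A_j$ have positive entries, that the $E_j$ are disjoint, and that {\rm(T)} holds. Then for each quasisymmetric map $\phi$ of $E$ onto an open subset of $E$ there is an $n$ such that
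\[ \mbox{for every } u\in J^n \mbox{ there is a word } w \mbox{ with } \phi\circ f_u=f_w \mbox{ on } E. \]
In particular, the quasisymmetric homeomorphisms of $E$ form the group $V_m$. Moreover, every quasisymmetric homeomorphism from $E$ onto a fibred self-affine set is affine on all pieces of some level.
\end{Thm}

The null set is described in Proposition 7. The other assumptions hold on a nonempty open set of systems, as we verify for $m=4$ at the end of the paper. We do not know whether the projection condition in Theorem 1 can be replaced by the assumption that the dimension exceeds one. Systems whose pieces overlap are not treated here.

Theorem 1 is proved in Section 2 and Theorem 2 in Section 3. Two ideas come from earlier work. The principle that parallel fibres force a constant dilation is due to Le Donne and Xie \cite{LX}, and was applied to carpets in \cite{KOR}. Magnifying a map where its dilation is nearly extremal is a device of \cite{CP,FM}. The step from one preserved direction to an affine map, Proposition 6, seems to be new.

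\section{Structure of limit maps}
In this section $E$ and $F$ are as in Theorem 1, and $\phi$ is a quasisymmetric map of $E$ onto an open subset of $F$. The maps of $F$ are called $g_j$, their matrices $B_j$, and other quantities belonging to $F$ carry a prime. Unless stated otherwise, the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the two systems and on $\eta$. We study $\phi$ on pieces of high level only. So the small distances in $F$ which occur below are less than the distance from $\phi(E)$ to $F\setminus\phi(E)$.

There are $\delta>0$ and $0<\alpha<\beta<1$ such that, in both systems,
\begin{equation}\label{sep}
|x-y|\ge\delta t_u \quad\mbox{if $u$ is the longest common prefix of $x\ne y$,}
\end{equation}
and such that $t_{uv}/t_u$ and $\ell_{uv}/\ell_u$ lie between $\alpha^{|v|}$ and $\beta^{|v|}$. Let $\xi_u$ be the unit row vector, defined up to sign, for which $\ell_u\xi_ux$ is the coordinate of $A_ux$ along the major axis. Then $\diam E_u\asymp\ell_u$, and
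\begin{equation}\label{flat}
|f_ux-f_uy|=\ell_u|\xi_u(x-y)|+O(t_u)\qquad\mbox{for } x,y\in E.
\end{equation}

An \emph{$r$-chain} is a finite sequence of points with steps of length at most $r$. A set is \emph{$r$-connected} if any two of its points are joined by an $r$-chain within the set. An \emph{$r$-strand} is an $r$-connected set which lies within distance $r$ of a line. By the projection condition, each piece $E_u$ is an $O(t_u)$-strand. Projecting a strand onto its line, we see that
\begin{equation}\label{strand}
\begin{array}{c}\mbox{points $x,y$ of an $r$-strand are joined in it by a $3r$-chain}\\ \mbox{with at most $1+|x-y|/r$ steps.}\end{array}
\end{equation}

There is $c>0$ such that for $x\in E$ and small $r$ we can choose $x_r\in E$ with $cr\le|x-x_r|\le r$. Put $D(x,r)=|\phi x-\phi x_r|$. By quasisymmetry there are homeomorphisms $\eta_1,\eta_2$ of $[0,\infty)$ with
\begin{equation}\label{qs}
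\eta_1\left(\frac{|x-y|}{r}\right)\le\frac{|\phi x-\phi y|}{D(x,r)}\le\eta_2\left(\frac{|x-y|}{r}\right)\qquad\mbox{for } y\in E.
\end{equation}
It follows that $D(x,r)\asymp D(y,r')$ whenever $r\asymp r'$ and $|x-y|\lesssim r$. We first show that $D$ is essentially constant along a piece which has a parallel neighbour.

\begin{Prop}
There is an integer $k_1$ with the following property. Let $v,v'$ be words of length at least $k_1$ with different first letters, and let $p$ be a long word with $\xi_p(E_v)\subset\conv\xi_p(E_{v'})$. Then $D(x,t_p)\asymp D(y,t_p)$ for all $x,y\in E_{pv}$.
\end{Prop}

\begin{Proof}
For each $x\in E_{pv}$ choose $x'\in E_{pv'}$ with $|x-x'|\asymp t_p$. This is possible by (\ref{sep}), (\ref{flat}) and the $O(t_p)$-connectedness of $E_{pv'}$. Let $q=q(x)$ be the longest common prefix of $\phi x$ and $\phi x'$, and write $D=D(x,t_p)$. We claim that
\begin{equation}\label{tq} t'_q\asymp D, \end{equation}
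with constants independent of $k_1$.

By (\ref{sep}) and (\ref{qs}) we have $\delta t_q'\le|\phi x-\phi x'|\lesssim D$. For the converse, use (\ref{strand}) to join $\phi x$ to $\phi x'$ in $F_q$ by an $O(t'_q)$-chain which stays within $O(D)$ of $\phi x$. Its preimage stays within $O(t_p)$ of $x$, so $D(\cdot,t_p)\asymp D$ along it. Since the preimage leaves the piece of level $|p|+1$ containing $x$, one of its steps has length at least $\delta t_p$. The image of this step has length $\gtrsim D$. This proves (\ref{tq}).

Now let $y\in E_{pv}$ with $|x-y|\lesssim t_{pv}$. Then $|x'-y'|\lesssim t_p$. By (\ref{strand}), $x'$ and $y'$ are joined by an $O(\beta^{k_1}t_p)$-chain within $O(t_p)$ of $x$. Choose $k_1$ so large that, by (\ref{qs}) and (\ref{tq}), the images of these steps and of the step from $x$ to $y$ are shorter than $\delta t'_q$. By (\ref{sep}), the first $|q|+1$ letters of the address do not change along such steps. Hence $q(y)=q(x)$. Since $E_{pv}$ is $O(t_{pv})$-connected, $q(x)$ is constant on $E_{pv}$, and (\ref{tq}) gives the assertion.
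\end{Proof}

For a word $u$, let $w=w(u)$ be the longest word with $\phi(E_u)\subset F_w$. The \emph{magnification} of $\phi$ at $u$ is
\[ \phi_u=g_w^{-1}\circ\phi\circ f_u:E\to F. \]
Its image is not contained in a piece of level one.

\begin{Prop}
Let $K\ge1$, and let $u$ be a long word such that $D(x,t_u)\le KD(y,t_u)$ for all $x,y\in E_u$. The following statements hold for $w=w(u)$, with constants depending also on $K$.
\begin{enumerate}
\item[(i)] $t'_w\asymp D(x,t_u)$ for $x\in E_u$.
\item[(ii)] For each $k\ge0$ there is $k'$, independent of $u$, such that $\phi_u$ maps each piece of level $k$ onto a union of pieces of level $k'$, and each piece of level $k'$ into a piece of level $k$.
\item[(iii)] $\ell'_w/t'_w\asymp\ell_u/t_u$, and for $x,y\in E$
\[ \frac{t_u}{\ell_u}+|\xi'_w(\phi_ux-\phi_uy)|\ \asymp\ \frac{t_u}{\ell_u}+|\xi_u(x-y)|. \]
\end{enumerate}
\end{Prop}

\begin{Proof}
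Let $D$ be one of the values $D(x,t_u)$, $x\in E_u$.

(i): The set $\phi(E_u)\subset F_w$ is $O(D)$-connected and meets two different pieces $F_{wj}$. So $t'_w\lesssim D$. On the other hand, $\phi(E_{u1})$ is a proper subset of the $O(t'_w)$-connected set $F_w$, and its distance from the rest of $F$ is $\gtrsim D$. So $t'_w\gtrsim D$.

(ii): If $|v|=k$, then $\phi(E_{uv})$ has distance $\gtrsim\eta_1(\delta\alpha^k)D$ from the rest of $F$. The pieces $F_{wq}$ with $|q|=k'$ are $O(\beta^{k'}D)$-connected. For large $k'$, each of them is therefore contained in $\phi(E_{uv})$ or disjoint from it. If $|v|=k'$, then $\phi(E_{uv})$ is $O(\eta_2(O(\beta^{k'}))D)$-connected, while different pieces $F_{wq}$ with $|q|=k$ have distance $\gtrsim\alpha^kD$. This gives the second statement.

(iii): The set $E_u$ is an $O(t_u)$-strand, and $\phi(E_u)$ is an $O(t'_w)$-strand. By (i) and (\ref{qs}), steps of length $O(t_u)$ in the first set correspond to steps of length $O(t'_w)$ in the second, in both directions. So (\ref{strand}) gives
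\[ 1+|\phi x-\phi y|/t'_w\asymp1+|x-y|/t_u\qquad\mbox{for } x,y\in E_u. \]
By (ii) with $k=0$, the diameter of $\phi(E_u)$ is comparable to $\ell'_w$. Comparing diameters gives the first assertion. The second follows from (\ref{flat}).
\end{Proof}

Consider injective maps $\psi_n:E\to F$ which satisfy (ii) with a common function $k\mapsto k'$. Each set $\psi_n(E_v)$ has only finitely many possible values, so along a subsequence all these sets are eventually constant. Then $\psi_n$ converges uniformly to an injective map $\psi$ which satisfies (ii), and
\begin{equation}\label{stable}
\psi_n(E_v)=\psi(E_v)\qquad\mbox{for each $v$ and all large $n$.}
\end{equation}
Thus these maps form a compact class, and (\ref{stable}) holds for every convergent sequence in it.
\smallskip

\emph{Covered words.} A \emph{limit direction} is a limit of vectors $\pm\xi_{u_n}$ with $\ell_{u_n}/t_{u_n}\to\infty$. The limit directions form a nonempty compact set $X$. If $\xi_{u_n}\to\xi$ in this way, then $\pm\xi_{u_nq}\to\xi A_q/|\xi A_q|$ for every word $q$. So $X$ is invariant under these maps. The directions of the vectors $\xi A_q$ form an infinite set, since otherwise their kernels would form an invariant finite union of lines.

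Let $k_0\ge k_1$. Suppose that $v,v'$ have different first letters and lengths between $k_1$ and $k_0$. The word $pv$ is called \emph{covered} if $\xi_p(E_v)\subset\conv\xi_p(E_{v'})$ for some such $v'$. It is called \emph{covered for $\xi$} if $\xi(E_{pv})$ lies in the interior of $\conv\xi(E_{pv'})$ for some such $v'$. The latter is an open condition on $\xi$. If $q$ is covered for $\xi=\lim\xi_{u_n}$ as above, then $u_nq$ is covered for large $n$. By Proposition 3, long covered words satisfy the assumption of Proposition 4, with $K$ depending on $k_0$.

\begin{Prop}
For $\xi\in X$, all sets $\xi(E_q)$ are intervals of positive length. If $k_0$ is large enough, then for each $\xi\in X$ some word of length at most $k_0$ is covered for $\xi$.
\end{Prop}

\begin{Proof}
Let $\xi=\lim\xi_{u_n}$. Since $E_{u_nq}$ is $O(t_{u_n})$-connected, the gaps of $\xi_{u_n}(E_q)$ have length $O(t_{u_n}/\ell_{u_n})$. So $\xi(E_q)$ is an interval. It has positive length because $E$ is not contained in a line.

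Suppose that for some $p$ the intervals $\xi(E_{pj})$, $j\in J$, have disjoint interiors. Their union is an interval, so two of them touch. Writing $\zeta=\xi A_p$, we have $\max\zeta(E_i)=\min\zeta(E_j)$ for some $i\ne j$. Thus the difference set $E_i-E_j$, which does not contain $0$, lies in the half-plane $\zeta\le0$ and meets its boundary line. This line then contains a boundary ray of the closed convex cone generated by $E_i-E_j$. That leaves only finitely many possible directions for $\zeta$.

Hence there are $p$ and $i\ne j$ such that $\xi(E_{pi})\cap\xi(E_{pj})$ has nonempty interior. The intervals $\xi(E_{pv'})$ with $v'\in jJ^{k_1}$ cover $\xi(E_{pj})$, so one of them has an interior point in $\xi(E_{pi})$. A small piece $E_{pv}\subset E_{pi}$ over this point gives a word $pv$ which is covered for $\xi$, once $k_0$ is large. By compactness of $X$, one $k_0$ serves for all $\xi$.
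\end{Proof}

We fix such a $k_0$. Applying the proposition to $\xi A_p$, we see that every word $p$ can be extended by at most $k_0$ letters to a word which is covered for $\xi$.
\smallskip

\emph{Limit triples.} A \emph{limit triple} $(\psi,\xi,\xi')$ is a limit of triples $(\phi_u,\pm\xi_u,\pm\xi'_{w(u)})$ along covered words $u$ with $\ell_u/t_u\to\infty$. By Propositions 4 and 5, limit triples exist and form a compact set. The set $\psi(E)$ is open in $F$ and is not contained in a piece of level one. By Proposition 4 (iii),
\begin{equation}\label{h}
\xi'\circ\psi=h\circ\xi\quad\mbox{on } E,
\end{equation}
where $h$ is a bi-Lipschitz function on the interval $\xi(E)$, with constants independent of the triple. We call the triple \emph{straight} if $h$ is affine.

Let $q$ be covered for $\xi$, and let $w$ be the longest word with $\psi(E_q)\subset F_w$. By (\ref{stable}),
\[ \left(g_w^{-1}\circ\psi\circ f_q,\ \frac{\xi A_q}{|\xi A_q|},\ \frac{\xi'B_w}{|\xi'B_w|}\right) \]
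is again a limit triple. We call it the \emph{restriction} to $q$. Its function $h$ is the original one on $\xi(E_q)$, up to affine changes of both variables.

A straight triple preserves one family of parallel lines. The next statement is the key to both theorems. It produces a second family when the direction varies. We use the inequality
\begin{equation}\label{supp}
|\max\zeta_1(Z)-\max\zeta_2(Z)-(\zeta_1-\zeta_2)z|\le|\zeta_1-\zeta_2|\,\diam Z
\end{equation}
for a compact set $Z$ and $z\in Z$. It holds because the difference of the maxima lies between two values of $\zeta_1-\zeta_2$ on $Z$.

\begin{Prop}
Let $(\psi_n,\xi_n,\xi'_n)$ be straight limit triples with pairwise different $\xi_n$, and let $\psi_n\to\psi$. Then $\psi$ is the restriction of an invertible affine map.
\end{Prop}

\begin{Proof}
Dividing (\ref{h}) by the slope, we can write
\begin{equation}\label{plane} \zeta_n\psi_n(x)=\xi_nx+c_n\qquad\mbox{for } x\in E, \end{equation}
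where $|\zeta_n|$ is bounded above and below. Pass to a subsequence along which $\theta_n=(\xi_n,\zeta_n,c_n)$ converges to $\theta=(\xi,\zeta,c)$, with $\theta_n\ne\theta$, and
\[ \frac{\theta_n-\theta}{|\theta_n-\theta|}\to(\dot\xi,\dot\zeta,\dot c)\ne0. \]
Then $\zeta\psi(x)=\xi x+c$ on $E$. Since all $\xi_n$ are unit vectors, $\dot\xi$ is orthogonal to $\xi$.

Fix a word $v$ and put $Z=\psi(E_v)$. By (\ref{stable}) and (\ref{plane}) we have, for large $n$, the exact equations
\[ \max\zeta_n(Z)=\max\xi_n(E_v)+c_n,\qquad\max\zeta(Z)=\max\xi(E_v)+c. \]
Subtract them, apply (\ref{supp}) on both sides, and divide by $|\theta_n-\theta|$. In the limit we obtain
\[ |\dot\zeta\psi(x)-\dot\xi x-\dot c|\le\diam Z+\diam E_v\qquad\mbox{for } x\in E_v. \]
As $v$ is arbitrary, $\dot\zeta\psi(x)=\dot\xi x+\dot c$ on $E$.

Suppose that $\dot\zeta=\lambda\zeta$. Then $\dot\xi x+\dot c=\lambda(\xi x+c)$ on $E$, so $\dot\xi=\lambda\xi$ and $\dot c=\lambda c$. Orthogonality gives $\lambda=0$, and hence $(\dot\xi,\dot\zeta,\dot c)=0$, a contradiction. So $\zeta$ and $\dot\zeta$ are independent, and the two equations show that $\psi$ is affine. It is invertible because $\psi(E)$ contains a piece of $F$.
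\end{Proof}

\noindent\emph{Proof of Theorem 1.} Clearly (ii) implies (i). Assume (i). Restricting the given map to a piece $E_u$ and composing with $f_u$, we obtain a map $\phi$ as above. Take any limit triple $(\psi,\xi,\xi')$.

\emph{Straightening.} Choose a point $s$ at which $h$ is differentiable, and $z\in E$ with $\xi z=s$. Extend the prefix of length $n$ of the address of $z$ by at most $k_0$ letters to a word $q_n$ covered for $\xi$. The interval $\xi(E_{q_n})$ shrinks to $s$, and its distance from $s$ is at most a constant times its length. On this interval, $h$ differs from its tangent line at $s$ by a vanishing fraction of that length. So every limit of the restrictions to the $q_n$ is straight.

\emph{Varying the direction.} Now start with a straight triple. All its restrictions are straight. The vectors $\xi A_p$ have infinitely many directions, and each $p$ has a covered extension by one of finitely many words. So among the restrictions there are infinitely many with different second components. A subsequence of their maps converges. By Proposition 6 the limit is affine, and it sends $E$ onto an open subset of $F$. This proves (ii).

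\emph{Counting.} Let $\gamma$ be as in (ii), and choose $w$ with $F_w\subset\gamma(E)$. After conjugating the system of $F$ by $\gamma^{-1}\circ g_w$, the set $F$ and its pieces $F_j$ are compact open subsets of $E$. There are only countably many such subsets. The affine maps of $F$ onto itself form a compact group, which is finite since $F$ contains no ellipse. So for given $F$ and $F_j$ there are only finitely many choices of $g_j$. \hfill$\Box$

\section{The group of quasisymmetries}
To determine the maps themselves, we have to exclude accidental affine symmetries. Let $\Gamma$ be the group generated by the $f_j$. We use two conditions.
\begin{enumerate}
\item[(G1)] Every affine map which sends $E$ onto an open subset of $E$ equals $f_q$ for a word $q$, possibly empty.
\item[(G2)] The $f_j$ generate $\Gamma$ freely, and the linear part of a nontrivial element of $\Gamma$ never has the eigenvalue $1$.
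\end{enumerate}

\begin{Prop}
Let $m\ge4$. Outside a countable union of proper real-analytic subsets of parameter space, {\rm(G2)} holds, and {\rm(G1)} holds whenever $E$ is fibred.
\end{Prop}

\begin{Proof}
For a nontrivial reduced group word $W$, the determinant of $W(A_1,\dots,A_m)-I$ is a rational function of the entries. It does not vanish at the generators of a Schottky subgroup of $SL_2(\R)$. This gives (G2).

\emph{Countably many candidates.} Let $E$ be fibred, and let $\gamma$ be affine with $\gamma(E)$ open in $E$. Since $\gamma$ is bi-Lipschitz, the assumption of Proposition 4 holds for all long words. (The proof of that proposition uses only that the sets are fibred.) So the magnifications $\gamma_u$ have only finitely many different images. They are affine, and $E$ has finitely many affine symmetries, so there are only finitely many maps $\gamma_u$. We have $\gamma_u\circ f_j=f_q\circ\gamma_{uj}$, where $q$ and $\gamma_{uj}$ depend only on $\gamma_u$ and $j$. Therefore $\tau=\pi^{-1}\gamma\pi$ is determined by a finite table. Thus, for all systems together, only countably many maps $\tau$ occur. Each is a continuous injection of $J^\infty$ with open image.

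Fix such a $\tau$ which is not of the form $\omega\mapsto q\omega$. If $\pi\tau\pi^{-1}$ is affine, it multiplies the signed areas of all triangles with vertices in $E$ by the same factor. This gives a family of equations, one for each pair of triples of addresses. They are real-analytic on the connected parameter set $\{\|A_j\|<1\}$. It suffices to show that they do not all hold identically.

\emph{A test system.} Suppose that they do. Choose an irrational rotation $R$ and points $a_j$ such that the vectors $R^n(a_i-a_j)$, with $n\ge0$ and $i<j$, are pairwise non-parallel, and such that no affine map permutes the $a_j$ nontrivially. The last requirement uses $m\ge4$. Take $A_j=\varepsilon R$ with small $\varepsilon$. The area equations imply that $\pi\tau\pi^{-1}$ preserves barycentric coordinates, so it is affine. Let $G_\varepsilon$ be its linear part.

Consider two addresses which agree in exactly $n$ initial letters and continue with $i$ and $j$. Let $n',i',j'$ be the corresponding data for their images under $\tau$. Then
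\begin{equation}\label{test}
\varepsilon^nG_\varepsilon\big(R^n(a_i-a_j)+O(\varepsilon)\big)=\varepsilon^{n'}\big(R^{n'}(a_{i'}-a_{j'})+O(\varepsilon)\big).
\end{equation}
Let $G_\varepsilon/\|G_\varepsilon\|\to G$ along a sequence $\varepsilon\to0$. If $G$ had rank one, then for all large $n$ the vector $R^{n'}(a_{i'}-a_{j'})$ would lie in its range. This would fix $n'$, whereas $n'\to\infty$ as $n\to\infty$. So $G$ is invertible.

Now (\ref{test}) shows that $n'-n$ is a constant $k$, and that $\varepsilon^{-k}G_\varepsilon$ tends to a matrix $G'$ with $G'R^n(a_i-a_j)=R^{n+k}(a_{i'}-a_{j'})$. Hence $\tau$ maps each cylinder of level $n$ into a cylinder of level $n+k$. It acts on the $m$ subcylinders by a permutation, which is induced by an affine map of the points $a_j$. All these permutations are trivial. So $\tau\omega=q\omega$, a contradiction.
\end{Proof}

From now on $E$ satisfies the assumptions of Theorem 2, together with (G2). Since the matrices are positive, $\ell_u/t_u\to\infty$ as $|u|\to\infty$, and we can take $\xi_u\in\C$. The limit directions then lie in a compact subset of the interior of $\C$. By (T), $E$ is fibred, and we assume (G1) as well.

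The lengths of the intervals $\xi(E_{qj})$ and $\xi(E_q)$ have a ratio of at least some constant $\rho>0$. We call $s\in\xi(E_q)$ \emph{central} for $q$ if its distance from both endpoints is at least $\rho/4$ times the length of $\xi(E_q)$.

\begin{Prop}
\begin{enumerate}
\item[(i)] The matrices $A_j$ preserve no finite union of lines.
\item[(ii)] Let $\xi,\xi'\ne0$, and consider those $\gamma\in\Gamma$ for which $\xi'\circ\gamma=\lambda\xi+c$ with constants $\lambda,c$. Two different such maps have different slopes $\lambda$, and they agree at exactly one point. Only finitely many of them have $|\lambda|$ in a given compact subset of $(0,\infty)$.
\item[(iii)] Let $\xi\in\C$. An interior point of $\xi(E_q)$ is central for some extension of $q$.
\item[(iv)] If $k_0$ is large enough, the following holds for all $\xi\in\C$. If $s$ is central for $q$, then $q$ has two extensions by at most $k_0$ letters which are covered for $\xi$, have disjoint pieces, and for which $s$ is central.
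\end{enumerate}
\end{Prop}

\begin{Proof}
(i) and (ii): Let $H\subset\Gamma$ be the stabilizer of the direction of $\xi'$. The eigenvalue on $\xi'$ is a homomorphism $H\to\R\setminus\{0\}$, and it is injective by (G2). So $H$ is an abelian subgroup of a free group, and hence trivial or infinite cyclic. It therefore has infinite index, which gives (i). The maps in (ii), if there are any, form a coset $H\gamma_0$. Their slopes are $\lambda_0\mu^k$, where $\mu$ is the eigenvalue of a generator of $H$. If $H$ is nontrivial, then $|\mu|\ne1$ by (G2). Also by (G2), each nontrivial element of $\Gamma$ has exactly one fixed point. This gives (ii).

(iii): Let $e$ be the endpoint of $\xi(E_q)$ nearest to $s$, and $d=|s-e|>0$. Consider the nested pieces in $E_q$ around a point over $e$. Their intervals have the endpoint $e$. The last one of length at least $2d$ has length less than $2d/\rho$. So $s$ is central for it, with strict inequalities.

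(iv): Replacing $\xi$ by $\xi A_q$, we may assume that $q$ is empty and $|\xi|=1$. By (T), $s$ is interior to the intervals of two words $pv$ and $pv'$, where $v,v'$ have different first letters. Again by (T), both words can be extended arbitrarily far with $s$ remaining interior. First extend $v'$ to length at least $k_1$. Then extend $v$ until it has length at least $k_1$ and $\xi(E_{pv})$ lies in the interior of $\xi(E_{pv'})$. Extend it further, by (iii), until $s$ is strictly central. This gives one of the required words, and exchanging $v$ and $v'$ gives the other. The conditions obtained are open in $(\xi,s)$, and the central pairs $(\xi,s)$ form a compact set. So the lengths are bounded.
\end{Proof}

Iterating (iv), we see that over each central point $s$ of $\xi(E)$ there are infinitely many points of $E$ with the following property:
\begin{equation}\label{rec}
\begin{array}{c}\mbox{the address has a sequence of prefixes, starting from the empty}\\ \mbox{word and growing by at most $k_0$ letters at a time, for which $s$}\\ \mbox{is central and which, except for the first, are covered for $\xi$.}\end{array}
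\end{equation}

\noindent\emph{Proof of Theorem 2.} Let $\phi$ map $E$ quasisymmetrically onto an open subset of $E$. By Proposition 8 (i), Section 2 applies with $F=E$. We fix $k_0$ as in Propositions 5 and 8, and we choose the vectors of all limit triples in $\C$. A triple is called \emph{trivial} if $\psi$ is the identity and $\xi'=\xi$. By (G1), if $\psi$ is affine then it is the identity, because $\psi(E)$ is not contained in a piece of level one. We show in three steps that all limit triples are trivial, and then return to $\phi$.
\smallskip

\emph{Step 1. Straight triples are trivial.} Let $(\psi,\xi,\xi')$ be straight, and let $p$ be any word. As in the proof of Theorem 1, there are extensions $q_n$ of $p$, covered for $\xi$, for which the restrictions $(\psi_n,\xi_n,\xi'_n)$ have pairwise different $\xi_n$ and $\psi_n$ converges. By Proposition 6 the limit is affine, so it is the identity.

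Fix $k$, and take $n$ so large that $\psi_n(E_v)=E_v$ for $|v|\le k$. In the notation of (\ref{plane}), we have $\max\zeta_n(E_v)=\max\xi_n(E_v)+c_n$ for these $v$. By (\ref{supp}),
\[ |(\zeta_n-\xi_n)x-c_n|\le|\zeta_n-\xi_n|\,\beta^k\,\diam E\qquad\mbox{for all } x\in E. \]
Since $E$ is not contained in a line, for large $k$ this forces $\zeta_n=\xi_n$ and $c_n=0$. Let us express this in the original coordinates, with $q=q_n$. There is a map $\gamma=f_w\circ f_q^{-1}\in\Gamma$ with
\[ \psi(E_q)=\gamma(E_q)\quad\mbox{and}\quad\xi'\circ\gamma=h\circ\xi. \]
The slope in the second equation is that of $h$. So by Proposition 8 (ii), $\gamma$ does not depend on $p$. As $p$ was arbitrary, continuity gives $\psi=\gamma$ on $E$. Hence $\psi$ is the identity, and (\ref{h}) gives $\xi'=\xi$.

By compactness, Step 1 has the following consequence.
\begin{equation}\label{near}
\begin{array}{c}\mbox{If the function $h$ of a limit triple is close enough to an affine}\\ \mbox{function, then $\psi(E_v)=E_v$ for all $|v|\le k_0$.}\end{array}
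\end{equation}

\emph{Step 2. Every word has an extension with trivial restriction.} Let a limit triple and a word $p$ be given, and let $\varepsilon>0$ be small. Choose a point of $\xi(E_p)$ where $h$ is differentiable and $|h'|$ is very close to the Lipschitz constant of $h$ on $\xi(E_p)$. Straighten at a point of $E_p$ over it. By Step 1, all limits of the resulting restrictions are trivial. Replacing our triple by one of these restrictions, we may therefore assume that
\begin{itemize}
\item $\psi(E_v)=E_v$ for $|v|\le k_0$,
\item the entries of $\xi'$ and $\xi$ agree up to factors $1+O(\varepsilon)$,
\item $h$ is increasing, with Lipschitz constant at most $1+\varepsilon$.
\end{itemize}

Let $q$ be covered for $\xi$, and suppose that $\psi(E_q)=E_q$. Then $h$ maps $\xi(E_q)$ onto $\xi'(E_q)$. Since $A_q$ is positive, the entries of $\xi'A_q$ and $\xi A_q$ also agree up to factors $1+O(\varepsilon)$, uniformly in $q$. So the average slope of $h$ on $\xi(E_q)$ is $1+O(\varepsilon)$. In view of the Lipschitz bound, $h$ differs there from an affine function by $O(\varepsilon)$ times the length of the interval. If $\varepsilon$ is small enough, (\ref{near}) applies to the restriction to $q$. It gives $\psi(E_{qv})=E_{qv}$ for $|v|\le k_0$.

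By induction, every point with property (\ref{rec}) is fixed by $\psi$. Over each central $s$ there are at least two such points. By (\ref{h}), their difference lies in the kernels of both $\xi$ and $\xi'$. So $\xi'=\xi$, and then $h(s)=s$ for all central $s$. Now take a covered word whose interval consists of central points. The restriction to it is straight, and hence trivial.
\smallskip

\emph{Step 3. All limit triples are trivial.} By Step 2, a dense subset of $E$ is a union of pieces on each of which $\psi$ equals some $\gamma\in\Gamma$ with $\xi'\circ\gamma=\lambda\xi+c$. Each $\lambda$ is a slope of $h$, so $|\lambda|$ is bounded above and below. By Proposition 8 (ii), only finitely many maps $\gamma_1,\dots,\gamma_r$ occur. The closed sets $Z_i=\{x\in E\mid\psi x=\gamma_ix\}$ cover $E$, and any two of them have at most one common point.

Let $s$ be interior to $\xi(E)$. By Proposition 8 (iii) and (iv), there are infinitely many points $z$ over $s$ such that $s$ is central for arbitrarily long prefixes of $z$. Choose one which lies in only one set $Z_i$. A small piece around it is contained in $Z_i$, and has $s$ in the interior of its interval. So $h$ is affine near $s$. Thus $h$ is affine on $\xi(E)$, and Step 1 applies.
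\smallskip

\emph{Step 4. Linking the pieces.} By Step 3 and compactness, $\phi(E_u)=E_{w(u)}$ for all long covered words $u$. Put $\gamma[u]=f_{w(u)}\circ f_u^{-1}$. Not every word is covered, so we must compare these maps across the remaining words. We claim that for each $k$ and all sufficiently long $p$,
\begin{equation}\label{link}
\gamma[pv]=\gamma[pv']\qquad\mbox{whenever $pv,pv'$ are covered and } |v|,|v'|\le k.
\end{equation}

Suppose that this fails for fixed $v,v'$ and words $p_n$ with $|p_n|\to\infty$ and $\xi_{p_n}\to\xi$. By Proposition 8 (iii) and (iv), each interior point of $\xi(E)$ is interior to the interval of a word covered for $\xi$. So $v$ and $v'$ are linked by finitely many such words, where consecutive intervals have a common interior point. Passing to a consecutive pair and to a subsequence, we may assume that $\xi(E_v)\cap\xi(E_{v'})$ contains an open interval $I$. In the rest of this argument, constants may depend on $v$ and $v'$.

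Let $x\in E_v$ with $\xi x\in I$. For large $n$ there is $y_n\in E_{v'}$ with $\xi_{p_n}y_n=\xi_{p_n}x$. The points $f_{p_n}x$ and $f_{p_n}y_n$ have distance $O(t_{p_n})$. Let $D_n=D(f_{p_n}x,t_{p_n})$. Their images under $\phi$ have distance $O(D_n)$. By Proposition 4 (i), the thicknesses of both $w(p_nv)$ and $w(p_nv')$ are comparable to $D_n$. By (\ref{sep}), these words therefore have the form $q_nw$ and $q_nw'$, with $w,w'$ of bounded length and $t_{q_n}\asymp D_n$. Along a subsequence, $w$ and $w'$ are constant and $\xi_{q_n}\to\xi'$.

By Step 3, the maps $f_{q_n}^{-1}\circ\phi\circ f_{p_n}$ converge on $E_v$ to $\gamma=f_w\circ f_v^{-1}$, and on $E_{v'}$ to $\gamma'=f_{w'}\circ f_{v'}^{-1}$. Also by Step 3, both $\xi'\circ\gamma$ and $\xi'\circ\gamma'$ are affine functions of $\xi$. The values of $\xi_{q_n}\circ f_{q_n}^{-1}\circ\phi\circ f_{p_n}$ at $x$ and at $y_n$ differ by $O(t_{q_n}/\ell_{q_n})$, which tends to zero. So these two affine functions agree at $\xi x$. This holds for every such $x$, so they agree on $I$ and have the same slope. By Proposition 8 (ii), $\gamma=\gamma'$. This means that $\gamma[p_nv]=\gamma[p_nv']$, a contradiction. So (\ref{link}) is proved.
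\smallskip

\emph{Conclusion.} By Proposition 5 and compactness, every long word $p$ has a covered extension $pv$ with $|v|\le k_0$. By (\ref{link}) with $k=k_0+1$, there is an $n$ such that for $|p|\ge n$ the map $\gamma[pv]$ does not depend on the choice of $v$, and does not change when $p$ is extended by one letter. Hence for each $u\in J^n$ there is a single $\gamma\in\Gamma$ such that every piece inside $E_u$ contains a piece $E_q$ with $\phi(E_q)=\gamma(E_q)$. By continuity, $\phi=\gamma$ on $E_u$. By (G1), $\phi\circ f_u=f_w$ for some word $w$. If $\phi$ is onto, then $\phi\in V_m$.

Finally, let $\phi$ map $E$ quasisymmetrically onto a fibred set $F$. Theorem 1 gives an affine map $\gamma$ and a word $w$ with $g_w(F)\subset\gamma(E)\subset F$. Then $\gamma^{-1}\circ g_w\circ\phi$ maps $E$ onto an open subset of $E$. So it is affine on all pieces of some level, and the same is true of $\phi$. \hfill$\Box$
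\medskip

We finish with an open set of systems which satisfy the geometric assumptions of Theorem 2. Let $m=4$ and
\[ f_j(x_1,x_2)=(0.6\,x_1,\ 0.1\,x_2)+(d_j,\ j\varepsilon),\qquad(d_1,\dots,d_4)=(0,\ 0.1,\ 0.3,\ 0.4). \]
The pieces are disjoint, since their projections onto the vertical axis are. In coordinates rotated by $45$ degrees the matrices are positive, and $\C$ corresponds to the cone $|\xi_2|\le\xi_1$. Fix a small $\varepsilon>0$, and consider any system close to this one and any $\xi\in\C$.

If we identify $\conv\xi(E)$ with $[0,1]$, the intervals $\conv\xi(E_j)$ are close to $[0,0.6]$, $[0.1,0.7]$, $[0.3,0.9]$ and $[0.4,1]$. They cover $[0,1]$. Since $\C$ is invariant, the same holds within every piece, and so $\xi(E)$ is an interval. Each point of $[0.15,0.85]$ is interior to two of the four intervals. A point of $(0,0.15)$ is interior to the first interval, whose left endpoint is $0$. Its relative position there is larger by a factor between $1.5$ and $2$. After finitely many such steps it falls into $[0.15,0.85]$. The right end is treated in the same way, and (T) follows.

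The unperturbed set is a diagonal carpet, whose rectangles can be moved vertically within its bi-Lipschitz class. For almost every small perturbation this freedom disappears, and the quasisymmetry group is $V_4$.

\end{document}
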